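# Reachability in Ordered Multi-Pushdown VASS

Claude

*Autonomous unpublished manuscript*

**Abstract.** A pushdown vector addition system with states (PVASS) combines one stack with counters that range over the natural numbers and have no zero tests. Its reachability problem was open for decades and has recently been shown decidable.

We show that reachability remains decidable with any number of stacks, provided that a stack is popped only when all earlier stacks are empty. This follows from a complete classification. For every pattern of recursion in a multiple context-free grammar, a condition on its cycles determines whether the pattern can be combined with counters. If the condition holds, reachability is decidable. Otherwise it is undecidable in some fixed dimension. The proof does not use the one-stack result.

## 1 Introduction

Pushdown automata model recursion, and vector addition systems with states (VASS) model unboundedly many threads or resources. Their combination is the pushdown VASS (PVASS). Balasubramanian, Majumdar, Thinniyam and Zetzsche [5] approached its reachability problem by letting transitions fire with fractional weights. They proved the relaxed problem NEXPTIME-complete, and asked which richer stack mechanisms can be combined with such continuous counters.

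There has since been progress on both the exact and the relaxed problem. Guttenberg, Keskin and Meyer [12] proved that exact reachability in PVASS is decidable. Continuous counters can now be added to almost any decidable model, including higher-order stacks [4]. Discrete counters cannot: with them, stacks of order two are already undecidable (see [4]). This leaves the question of how much recursion beyond one stack is compatible with exact counters.

The question arises in multi-threaded programs, which need one stack per thread. Two unrestricted stacks simulate a Turing machine, so access to them must be limited. A standard and permissive limitation is to order the stacks [9]. Any stack may be pushed, but only the first non-empty one may be popped. This subsumes bounded context switching and, more generally, bounded numbers of phases [2, 14].

**Contribution.** Our main result is that exact counters can be added to this model.

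**Theorem 1.1.** *Reachability in ordered multi-pushdown VASS is decidable.*

We obtain it from a classification for multiple context-free grammars [20]. Their nonterminals derive tuples of words, whose components we call *strands*. The *skeleton* of a grammar records how its productions rearrange strands. A grammar or skeleton is *stable* if every cycle, however often it is repeated, keeps as many strands apart as its narrowest nonterminal has.

**Theorem 1.2.** *Reachability along stable grammars is decidable. For every unstable skeleton, reachability along the grammars with that skeleton is undecidable in some fixed dimension.*

Theorem 1.1 has two further consequences.

- A *phase* is a part of a run in which only one stack is popped. Runs with a given number of phases can be simulated by ordered stacks, preserving the language [2]. So phase-bounded reachability is decidable for multi-stack programs with shared counters.
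- The transition sequences between two configurations of a continuous VAS form an effectively regular language [4]. So Theorem 1.1 still holds when the machine also has continuous counters.

Our algorithm enumerates runs and certificates of unreachability. We obtain no complexity bound.

**Ingredient I: Mirror strands.** Symbols pushed on the last stack are processed in reverse order. Giving each strand a mirror image therefore removes one stack, and this preserves stability.

**Ingredient II: Nesting fixed points.** In a stable grammar, the narrowest nonterminals of a component behave like VASS configurations: a surplus added to a subderivation can be passed up to the root. We treat the rest of the component as an infinite set of rules. We isolate a property of rule sets, *tameness*, which survives taking such fixed points.

**Ingredient III: An exact continuous relaxation.** The derivable facts lie in finitely many translates of a polyhedral cone, and they fill these asymptotically. Each face of the cone is either filled as well, or is governed by a system of smaller rank.

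**Ingredient IV: Closing the invariant.** A certificate must include some underivable facts from deep inside the cone. A rule may combine many of them, so errors could accumulate. We prevent this with finitely many linear potentials that never decrease.

**Ingredient V: Zero tests from young strands.** Along an unstable cycle, there is always a strand of bounded age. Such strands serve as registers that are emptied exactly.

**Related work.** The closest result is the one-stack case [12], which was preceded by the one-counter case [6]. To our knowledge, decidability has not been shown for two or more ordered stacks.

Certifying unreachability by semilinear sets, and separating sets by induction on dimension, are due to Leroux [16]. Bizière, Leroux and Sutre build such invariants forwards, by adding the deep part of a cone, and thereby solve reachability for branching VASS [7, 8]. We follow that plan in Section 5.6. Tame sets are a non-effective form of the approximations used by Guttenberg, Czerwiński and Lasota [11]. They, like Reinhardt [19], nest monotone transitive closures, which is the case of one recursive premise per rule.

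The pumping in Section 5.4 is that of the classical algorithm [13, 15, 18], and the induction on rank resembles [17]. Section 3 adapts Atig's elimination of the last stack [1]. Section 6 uses symmetric updates to obtain zero tests, as in [3].

## 2 Preliminaries

We write $e_i$ for the unit vectors. For $u,v\in\mathbb N^d$ and a word $w$ over $\mathbb Z^d$, we write $u\xrightarrow{w}v$ if adding the letters of $w$ in order leads from $u$ to $v$ without leaving $\mathbb N^d$.

A *linear set* has the form $b+\mathbb Np_1+\dots+\mathbb Np_m\subseteq\mathbb Z^n$. Its dimension is that of the span of its *periods* $p_i$. *Semilinear sets* are finite unions of linear sets. They are effectively the Presburger-definable sets [10]. The dimension of a semilinear set is the largest dimension of a linear subset.

**Machine models.** An *ordered multi-pushdown VASS* has finitely many states, $k$ stacks and $d$ counters over $\mathbb N$. A transition changes the state, adds a vector of $\mathbb Z^d$ to the counters, and pushes or pops at most one symbol. Stack $i$ can be popped only when stacks $1,\dots,i-1$ are empty.

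An *ordered automaton* has no counters, and its transitions read a letter or $\varepsilon$ instead. It accepts along runs from its initial to its final state with all stacks empty at both ends.

**Grammars.** Each nonterminal $A$ has a *fan-out* $|A|\ge1$ and derives tuples of $|A|$ strands. The start symbol has fan-out 1. There are four kinds of productions.

- *Empty:* $A$ derives $(\varepsilon,\dots,\varepsilon)$.
- *Update:* $A$ takes a tuple of $B$, where $|A|=|B|$, and attaches a letter or $\varepsilon$ to one end of one strand.
- *Join:* $A$ juxtaposes a tuple of $B$ and a tuple of $C$, where $|A|=|B|+|C|$.
- *Merge:* $A$ takes a tuple of $B$ and concatenates its strands according to a fixed partition into $|A|$ non-empty ordered lists.

These are multiple context-free grammars with productions broken into elementary operations.

The *graph* of a grammar has an edge from each nonterminal used by a production to the head of that production. The edge carries a map, which sends each strand to the strand of the head that contains it. A closed walk thus induces a map from a set of strands to itself. The number of periodic points of this map is at most the least fan-out on the walk. The grammar is *stable* if the two numbers are equal for every closed walk.

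A *skeleton* is a grammar without updates in which every nonterminal occurs in a derivation from the start symbol. A grammar *has* a given skeleton if its nonterminals can be mapped to those of the skeleton so that:

- fan-outs and the start symbol are preserved;
- the two nonterminals of an update have the same image;
- every other production is mapped to a production of the skeleton.

A grammar with a stable skeleton is stable.

**Decision problems.** *Reachability* for machines asks whether one given configuration can reach another. *Reachability along a grammar* over a finite alphabet in $\mathbb Z^d$ asks, given $u$ and $v$, whether the grammar derives a word $w$ with $u\xrightarrow{w}v$.

**Example 2.1.** A context-free production $A\to BC$ is a join followed by a merge. Every closed walk then visits a nonterminal of fan-out 1, so context-free grammars are stable.

Now let $B$ merge a triple $(x,y,z)$ of $A$ into $(xy,z)$, and let $A$ join $B$ with an empty strand. The cycle maps the strands $1,2,3$ to $1,1,2$. It has one periodic point and least fan-out 2, so it violates stability.

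## 3 From ordered stacks to stable grammars

A machine can begin by pushing the source stack contents and end by popping the target contents in order. So we may assume that source and target have empty stacks. Theorem 1.1 then follows from Theorem 1.2 and the next proposition.

**Proposition 3.1.** *Given an ordered automaton over $\Sigma$, one can compute a stable grammar for its language.*

*Proof.* We use induction on the number $k$ of stacks. For $k=0$, nonterminals of fan-out 1 suffice. Let $k\ge1$, and assume that pushes on stack $k$ read $\varepsilon$.

For a triple $\tau=(p,\gamma,q)$, let $X_\tau$ be the language of the following runs. They start in state $p$ with $\gamma$ on stack $k$ and nothing else stored. Their first transition pops $\gamma$, and they end in $q$ with all stacks empty. After adding a fresh initial state and symbol, the given language is one of the $X_\tau$.

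Cut such a run just before its second pop of stack $k$, or at its end if there is none. Stacks $1,\dots,k-1$ are empty there. Suppose that the first part reads $u$, pushes $\gamma_1,\dots,\gamma_m$ on stack $k$, and ends in state $p_m$. The remainder consists of runs for $\tau_m,\dots,\tau_1$, where $\tau_i=(p_i,\gamma_i,p_{i-1})$ and $p_0=q$. Conversely, any such parts combine into a run.

Let $K_\tau$ be the language of the first parts, where the $i$-th push on stack $k$ reads the new letter $\tau_i$. An ordered automaton with $k-1$ stacks accepts $K_\tau$, by guessing each $p_i$ and remembering the latest one. The languages $X_\tau$ are the least solution of
$$X_\tau\supseteq u\,X_{\tau_m}\cdots X_{\tau_1},$$
where $u$ and $\tau_1\cdots\tau_m$ range over the two projections of a word of $K_\tau$.

Take disjoint stable grammars for the $K_\tau$. Replace every strand by a *direct* and a *mirror* strand, and change the productions as follows.

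- Joins act on both kinds of strand. Merges do too, concatenating mirror strands in reverse order.
- A letter of $\Sigma$ is attached to the direct strand.
- To attach a letter $\tau'$, join with a new nonterminal $X_{\tau'}$ of fan-out 1, and merge its strand onto the opposite end of the mirror strand.
- $X_\tau$ concatenates the direct and the mirror strand of the start symbol for $K_\tau$.

This grammar generates the least solution. A closed walk through some $X_\tau$ has least fan-out 1 and one periodic point. Any other closed walk comes from a closed walk in a grammar for some $K_\tau$, with both numbers doubled. So the grammar is stable. ∎

## 4 From stable grammars to monotone systems

This section reduces the first half of Theorem 1.2 to a statement about fixed points, Theorem 4.3.

### 4.1 Tame sets

An *interior direction* of $L=b+\sum_i\mathbb Np_i$ is a vector $\sum_i n_ip_i$ with all $n_i\ge1$. A set $X$ *fills* $L$ if, for every $x\in L$ and every interior direction $p$, we have $x+tp\in X$ for all large $t\in\mathbb N$.

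If $X$ fills $L$, then it fills every linear $L'\subseteq L$ of the same dimension. Indeed, an interior direction $p$ of $L'$ lies in the relative interior of the cone of the $p_i$. So some multiple $cp$ is an interior direction of $L$, and we apply the definition to $x,x+p,\dots,x+(c-1)p$.

A set $X\subseteq\mathbb Z^n$ is *tame* if, for every semilinear $S$, the set $X\cap S$ is covered by finitely many linear subsets of $S$ that $X$ fills. No effectiveness is required.

**Lemma 4.1.**

*(a) Semilinear sets are tame. Tame sets are closed under finite unions, finite intersections, and images and preimages under integer affine maps.*

*(b) If $X_1,\dots,X_r$ are tame and their product lies in a semilinear set $S$, then so does the product of some semilinear sets $X_i'\supseteq X_i$.*

*(c) The real affine functions that are nonnegative on a tame set form a rational polyhedral cone.*

*Proof.* (a) Semilinear sets and unions are immediate. For $f(X)\cap S$, take the image of a cover of $X\cap f^{-1}(S)$.

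It remains to treat $X=\bigcap_i f_i^{-1}(X_i)$. We cover $X\cap S$ for linear $S$, by induction on $\sum_i\dim f_i(S)$. Cover each $X_i\cap f_i(S)$ by filled linear subsets of $f_i(S)$. Then $X\cap S$ is covered by finitely many linear sets $S'\subseteq S$ such that each $f_i(S')$ lies in one of these subsets. If $\dim f_i(S')=\dim f_i(S)$ for all $i$, then each $X_i$ fills $f_i(S')$, so $X$ fills $S'$. Otherwise the induction hypothesis applies to $S'$.

(b) We first separate disjoint tame sets $X,Y$ by a semilinear set. We work inside a semilinear set $S_0$, by induction on its dimension. Let $S_X,S_Y\subseteq S_0$ be the unions of filled covers. Then $S_X\cap S_Y$ has smaller dimension than $S_0$, since otherwise $X$ and $Y$ would fill a common linear set. Take $S_X\setminus S_Y$ together with a separator inside $S_X\cap S_Y$.

Now consider the $x_1$ with $(x_1,\dots,x_r)\notin S$ for some $x_2\in X_2,\dots,x_r\in X_r$. They form a tame set disjoint from $X_1$. Replace $X_1$ by a separator, and continue with $X_2,\dots,X_r$.

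(c) Cover the tame set $X$ by filled linear sets $b+P$, where $P$ is the monoid of periods. By Dickson's lemma, $X\cap(b+P)$ lies in finitely many sets $x+P$ with $x\in X$. An affine function is nonnegative on $X$ exactly when it is nonnegative at these points $x$ and its linear part is nonnegative on the periods. The latter is necessary because it holds for all interior directions. ∎

### 4.2 Tame rule sets

A *fact* is an integer vector with a tag from a finite set. Semilinearity and tameness are understood tag by tag. A *rule* $(y;x_1,\dots,x_r)$ has a conclusion $y$ and $r\ge0$ premises. A rule set $R$ may be infinite, and $r$ may be unbounded. We write $R(X)$ for the conclusions of the rules with all premises in $X$.

For a set $W$ of *weighted facts* $(x,w)$ with $w\in\mathbb Z^e$, put
$$R[W]=\{(y,w_1+\dots+w_r)\mid (y;x_1,\dots,x_r)\in R,\ (x_i,w_i)\in W\text{ for all }i\}.$$
We call $R$ *tame* if the following hold for every $e$ and every tame $W$.

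- **(T1)** $R[W]$ is tame.
- **(T2)** For every semilinear $T\supseteq R[W]$, there is a semilinear $W'\supseteq W$ with $R[W']\subseteq T$.

Weights can count the premises in a semilinear set, and can add them up. They can also single out one premise: allow it the weight $(x,1)$, give the others weight $0$, and look at the sums whose last entry is 1.

The *composition* $R\circ R'$ attaches a rule of $R'$ to every premise of a rule of $R$. A *filter* of $R$ keeps the rules for which $(y,\sum_i f(x_i))$ lies in a given semilinear set, where $f$ is Presburger-definable.

**Lemma 4.2.** *Presburger-definable rule sets with boundedly many premises are tame. Tame rule sets are closed under unions, compositions and filters.*

*Proof.* The first claim follows from Lemma 4.1(a,b), intersecting the supersets obtained for the different premises. Unions are immediate. For compositions, use $(R\circ R')[W]=R[R'[W]]$. For filters, append $f(x)$ to the weight of each $x$, impose the condition, and project. ∎

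### 4.3 Monotone systems

A *system* $(R,C,W)$ consists of a tame rule set $R$, a semilinear set $C$ of *internal* facts containing all conclusions, and a tame set $W$ of *inputs* disjoint from $C$. Its *solution* $\mu$ is the least set with $R(\mu\cup W)\subseteq\mu$. A rule is *live* if all its premises are in $\mu\cup W$.

The system is *solvable* if $\mu$ is tame and, for every semilinear $T\supseteq\mu$, there are semilinear sets $I\subseteq T\cap C$ and $W'\supseteq W$ with
$$W'\cap C=\emptyset\qquad\text{and}\qquad R(I\cup W')\subseteq I.$$
We call $I$ an *invariant*.

A *monotone* system comes with a lattice $\Lambda\subseteq\mathbb Z^n$ and a set of coordinates called *ports*. Some ports are grouped into disjoint *pairs*. We use the following notation.

- $M$ is the set of vectors of $\Lambda$ that are nonnegative on all ports.
- $\Delta$ is the monoid generated by the vectors $e_i+e_j$ for the pairs $\{i,j\}$. We require $\Delta\subseteq\Lambda$.
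- A *cell* consists of the facts with a given tag, in a given coset of $\Lambda$, that are nonnegative on all ports.- A *side* $\sigma$ contains one port of each pair, and $\bar\sigma$ contains the other. The vector $\sigma(a)$ takes, on both ports of each pair, the value of $a$ at the port in $\sigma$. It is zero elsewhere.

The set $C$ must be a finite union of cells, and every rule, with conclusion $y$, must satisfy the following.

- **(M1)** Adding $a\in M$ to $y$ and to one internal premise gives a rule.
- **(M2)** Adding $\delta\in\Delta$ to $y$ gives a rule.
- **(M3)** For any two internal premises $x,x'$, there is a side $\sigma$ with this property: if $a\in M$, $\delta\in\Delta$ and $\delta\le\sigma(a)$, then adding $a$ to $y$ and $x$, and $\delta$ to $x'$, gives a rule. The same holds with $x,x'$ exchanged and $\bar\sigma$ in place of $\sigma$.
- **(M4)** If the rule is live, $x,x'$ are two internal premises and $i$ is an unpaired port, then coordinate $i$ is bounded on $\mu\cap(x+M)$ or on $\mu\cap(x'+M)$.

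In our application, a pair holds the values of one counter before and after one strand. Unpaired ports and (M4) arise only during the induction in Section 5, which proves the following.

**Theorem 4.3.** *Every monotone system is solvable.*

The *star* $R^*$ consists of the rules obtained from finite non-empty trees of $R$-rules. The conclusion is the root. The premises are the open leaves, which must lie outside $C$.

**Corollary 4.4.** *If $R$ is tame, satisfies (M1)–(M3), and all ports are paired, then $R^*$ is tame.*

*Proof.* Let $W$ be a tame set of weighted facts. Those over $C$ are irrelevant, so discard them. Treat weighted facts as facts, and let the rules add the weights. This gives a monotone system with lattice $\Lambda\times\mathbb Z^e$, inputs $W$ and solution $R^*[W]$. Its solvability gives (T1) and (T2). ∎

### 4.4 The algorithm

Call a rule set *constructible* if it is built from Presburger-definable rule sets with boundedly many premises, using unions, compositions, and stars as in Corollary 4.4. Constructible rule sets are tame.

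For constructible $R$ and semilinear $W,T$, the inclusion $R[W]\subseteq T$ is semi-decidable, by induction on the construction.

- In the base case it is a Presburger sentence. Unions are immediate.
- For $R\circ R'$, search for a semilinear $U$ with $R'[W]\subseteq U$ and $R[U]\subseteq T$. If the inclusion holds, (T2) provides one.
- For $R^*$, discard the part of $W$ over $C$, and search for a semilinear $I\subseteq T$ with $R[I\cup W]\subseteq I$. If the inclusion holds, Theorem 4.3 provides one.

Now fix a stable grammar. A fact for a nonterminal $A$ of fan-out $r$ is a tuple $(u_1,v_1,\dots,u_r,v_r)\in\mathbb N^{2rd}$ tagged with $A$. It is *true* if $A$ derives some $(w_1,\dots,w_r)$ with $u_j\xrightarrow{w_j}v_j$ for all $j$.

Each production gives an evident Presburger-definable rule set with at most two premises. We let these rules *lift* a premise before using it, by adding a vector of $\mathbb N^d$ to both $u_j$ and $v_j$, independently for each $j$. Lifting preserves truth, so the derivable facts are exactly the true ones.

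For a set $\mathcal N$ of nonterminals, let $R_{\mathcal N}$ be the rules obtained from non-empty trees whose rules have heads in $\mathcal N$ and whose open leaves lie outside $\mathcal N$.

**Lemma 4.5.** *$R_{\mathcal N}$ is effectively constructible.*

*Proof.* We use induction on the number of distinct fan-outs in $\mathcal N$, for all stable grammars at once. The strongly connected components of $\mathcal N$ can be combined by unions and compositions, using identity rules for the open leaves. So assume that $\mathcal N$ is strongly connected, and let $r$ be its least fan-out.

A walk in $\mathcal N$ between nonterminals of fan-out $r$ extends to a closed walk. By stability, it therefore induces a bijection on strands. Colour the strands of a nonterminal of fan-out $r$ bijectively with $1,\dots,r$, and pass the colours down through the productions. Replace the members of $\mathcal N$ by all coloured copies obtained in this way. This preserves stability, and $R_{\mathcal N}$ is recovered by forgetting colours.

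Let $\mathcal N_0$ be the copies of fan-out $r$, and $\mathcal N_1$ the others. Copies in $\mathcal N_0$ are coloured bijectively, so we list the coordinates of their facts by colour. Let $C$ be the set of these facts.

Let $R$ consist of the productions with head in $\mathcal N_0$, with $R_{\mathcal N_1}$ attached to their premises in $\mathcal N_1$. By induction, $R$ is constructible. We check (M1)–(M3) for $\Lambda=\mathbb Z^{2rd}$, pairing each coordinate of $u_j$ with the corresponding one of $v_j$.

A rule of $R$ is witnessed by $r$ counter runs. These pass through lifted strands of the premises, and strand $j$ of each internal premise occurs in run $j$. Raising an entire run gives (M2).

To add $(a_j,a_j')$ to strand $j$ of a premise $x$, raise run $j$ by $a_j$ before that strand and by $a_j'$ after it. All other premises are merely lifted further, which gives (M1). Strand $j$ of another internal premise $x'$ is lifted further by $a_j$ if it precedes that of $x$, and by $a_j'$ otherwise. Any part of this lift may instead be added to $x'$ itself, which gives (M3).

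Hence $R^*$ is constructible. We obtain $R_{\mathcal N}$ from $R^*$ and $R_{\mathcal N_1}$ by unions and compositions. ∎

When $\mathcal N$ contains all nonterminals, $R_{\mathcal N}(\emptyset)$ is the set of true facts. Taking for $T$ the complement of one fact, we can semi-decide that this fact is false. We can semi-decide that it is true by enumerating derivations. This proves the first half of Theorem 1.2, given Theorem 4.3.

## 5 Solving monotone systems

We prove Theorem 4.3 by induction on the rank of $\Lambda$. Fix a monotone system, and suppose that all monotone systems of smaller rank are solvable. A port that vanishes on $\Lambda$ is constant on each cell, and we no longer count it as a port.

### 5.1 Reduction to two cases

**Lemma 5.1.** *Let $(R,C,W)$ be any system.*

*(a) If a filter of $R$ keeps all live rules and gives a solvable system, then $(R,C,W)$ is solvable.*

*(b) Partition $C$ into semilinear sets $C_1,\dots,C_m$ such that no live rule with conclusion in $C_j$ has a premise in a later set. Let the $j$-th layer have internal facts $C_j$, the rules with conclusion in $C_j$ and no later premise, and inputs $W\cup(\mu\cap\bigcup_{i<j}C_i)$. If each layer is solvable whenever its inputs are tame, then $(R,C,W)$ is solvable.*

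*Proof.* (a) The solution is unchanged, so it is tame. By (T2), there is a semilinear $U\supseteq\mu\cup W$ such that all rules with premises in $U$ pass the filter. Choose $I$ and $W'$ for the filtered system inside $U$.

(b) The solution of layer $j$ is $\mu\cap C_j$, which is tame by induction on $j$. By (a), we may delete the rules with a later premise. Choose $I_j$ and $W_j'$ for $j=m,\dots,1$, with $I_j\subseteq T\cap W_{j+1}'\cap\dots\cap W_m'$. Take $I=\bigcup_jI_j$ and $W'=\bigcap_jW_j'\setminus C$. ∎

A *step* $x\to y$ is given by a rule with conclusion $y$, a premise $x\in C$, and all other premises in $\mu\cup W$. The solution is closed under steps. The *step graph* has the cells as vertices, and an edge with *effect* $y-x$ for each step.

By (M1), a step can be shifted by any $a\in M$. So any fixed walk can be followed from every fact of its first cell whose ports are large enough. Likewise, it can be followed into every such fact of its last cell.

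Link two cells if a live rule has a premise in the first and its conclusion in the second. Apply Lemma 5.1(b) to the strongly connected components of these links. The layers are monotone, so we may assume that there is one component. If $\mu=\emptyset$, then (T2) lets us take $I=\emptyset$. Otherwise every cell meets $\mu$, and the step graph is strongly connected.

Suppose that no live rule has two internal premises. By Lemma 5.1(a), we may delete all rules with two or more. We then declare all ports unpaired. Cover $R(W)$ by filled linear sets, each inside one cell. For each such set $L$, form the system in which rules without internal premises must conclude in $L$. These systems have the same steps. The union of their solutions is $\mu$, and a union of their invariants is an invariant.

We are left with two cases, both with a strongly connected step graph.

- **Linear case.** Rules have at most one internal premise, and no ports are paired. All derivations start in a linear set $L=b+P$ that lies in one cell and is filled by $\mu$.
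- **Branching case.** Every cell meets $\mu$, and some live rule has two internal premises.

### 5.2 Labelling by faces

A *frame* consists of three objects.

- A lattice $\Gamma$ with $\Delta\subseteq\Gamma\subseteq\Lambda$.
- A finite family $\Phi$ of integer linear forms, none vanishing on $\Gamma$. It consists of the ports and of further forms that vanish on $\Delta$. We put $Q=\{a\in\Gamma\mid\varphi(a)\ge0\text{ for all }\varphi\in\Phi\}$, so that $\Delta\subseteq Q\subseteq M$.
- A semilinear set $H$ with $\mu\subseteq H\subseteq C$ and $H+Q\subseteq H$. Within each cell, $H$ lies in one coset of $\Gamma$, and each $\varphi\in\Phi$ is bounded below on $H$.

Write $x\preceq y$ if $y\in x+Q$. By Dickson's lemma, this is a well-quasi-order on $H$. Hence upward-closed and downward-closed subsets of $H$ are semilinear. The *depth* of a fact $x$ is $\min_{\varphi\in\Phi}\varphi(x)$, which is $\infty$ if $\Phi$ is empty. The *support* of $p\in Q$ is $\{\varphi\in\Phi\mid\varphi(p)>0\}$.

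Let $D\subseteq H$ be downward closed and of bounded depth. A *label* of $x\in D$ is a maximal support among the vectors $p\in Q$ with $x+\mathbb Np\subseteq D$. Whether this inclusion holds depends only on $x$ and the support of $p$. Every label $F$ is a proper subset of $\Phi$, so the lattice
$$\Gamma_F=\{a\in\Gamma\mid\varphi(a)=0\text{ for all }\varphi\in\Phi\setminus F\}$$
has smaller rank than $\Lambda$.

**Lemma 5.2.** *The facts with label $F$ lie in finitely many cosets of $\Gamma_F$. Every fact of $H$ in such a coset has label $F$.*

*Proof.* Let $p\in Q$ have support $F$. Any two facts $x,x'\in H$ in the same coset satisfy $x\preceq x'+tp$ and $x'\preceq x+tp$ for large $t$. This gives the second claim.

If the first claim fails, there is a chain $x_1\preceq x_2\preceq\cdots$ of facts with label $F$ in distinct cosets, along which each form is constant or strictly increasing. The support of $q=p+x_2-x_1$ strictly contains $F$. Each $x_1+tq$ lies below some $x_k+t'p$, and so belongs to $D$. This contradicts the maximality of $F$. ∎

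Let $C_F$ be the facts of $C$ in these cosets. We define two *labelled systems*. Both have inputs $W$ and internal facts $(F,x)$ for $x\in C_F$. Their rules are those of $R$, with labels added to the conclusion and the internal premises.

- In the *forward* system, the label of each premise must be contained in that of the conclusion.
- In the *backward* system, it must contain that of the conclusion.

Both rule sets are tame by Lemma 4.2, and both solutions project into $\mu$.

The labels divide each system into layers as in Lemma 5.1(b). Give layer $F$ the lattice $\Gamma_F$, the ports in $F$, and the pairs contained in $F$. It inherits (M1)–(M3). It also inherits (M4) for ports that were already unpaired. By the induction hypothesis, we obtain:

> (∗) A labelled system is solvable if, in each layer $F$, condition (M4) holds for the ports in $F$ whose partner is outside $F$.

### 5.3 When the ports cannot all be large

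Suppose that $\mu$ does not contain facts with all ports arbitrarily large. Use the frame with $\Gamma=\Lambda$, with $\Phi$ the ports, and with $H=C$. The downward closure $D$ of $\mu$ has bounded depth. By (M2), we have $D+\Delta\subseteq D$, so every label contains all paired ports. By (∗), the forward system is solvable.

By (M1), we have $R(D\cup W)\subseteq D$. By (T2), this remains true for some semilinear $W_0\supseteq W$, disjoint from $C$, in place of $W$.

Consider a rule with conclusion $y$ and premises in $D\cup W_0$. Choose any labels for its internal premises, witnessed by vectors $p_i$. By (M1), we have $y+\mathbb N\sum_ip_i\subseteq D$. So $y$ has a label containing all the chosen ones.

It follows that $\mu$ is the projection of the labelled solution, and is therefore tame. It also follows that a labelled invariant, with inputs inside $W_0$, projects to an invariant. We can choose it to project into any given semilinear $T\supseteq\mu$. So the system is solvable.

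### 5.4 The interior

From now on, $\mu$ contains facts with all ports arbitrarily large. By following walks, we find such facts in every cell. In the branching case, (M4) then implies that all ports are paired.

Call a linear form $\psi$ *increasing* if it is nonnegative on the effects of all closed walks at a fixed cell $c_0$. This holds exactly when there are numbers $\pi(c)$ such that the *potential*
$$\hat\psi(x)=\psi(x)-\pi(\text{cell of }x)$$
never decreases along a step. Indeed, take for $\pi(c)$ the infimum of $\psi$ over the walks from $c_0$ to $c$. In particular, the choice of $c_0$ is irrelevant. If the steps form a tame set, then the pairs $(\psi,\pi)$ form a rational polyhedral cone, by Lemma 4.1(c).

**Lemma 5.3.** *There is a frame with the following properties.*

*(i) $H$ is closed under steps. The effect of each edge translates the coset of its source cell onto that of its target cell. $H$ contains all facts in these cosets whose depth is large enough.*

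*(ii) If $x\in H$ and $p\in Q$ has support $\Phi$, then $x+tp\in\mu$ for all large $t$.*

*Proof.* **A pump.** In the linear case, let $c_0$ be the cell of $L=b+P$. Some fact of $\mu\cap c_0$ exceeds $b$ on all ports. It is reached by steps from some $b'\in L$, with total effect $u$, say. Then $u$ is positive on the ports where $P$ vanishes.

In the branching case, fix a live rule with conclusion $y_0$ and two internal premises $x_0$ and $b$. Let $\sigma$ be the side given by (M3). Let $c_0$ be the cell of $b$, and put $P=\Delta$, $L=b+P$ and $u=0$. By (M2), $L\subseteq\mu$.

In both cases, $L$ has an interior direction $p_0$ such that $p_0+u$ is positive on all ports.

In the branching case, we also use the linear map $\rho(a)=a-\bar\sigma(a)$, which vanishes on $\Delta$. Given $x\in\mu\cap c_0$, choose $\delta\in\Delta$ with $a=x+\delta-b\in M$. Since $b+a\in\mu$, condition (M3) gives a step $x_0+\bar\sigma(a)\to y_0+a$. So there is an edge from the cell of $x_0$ to that of $y_0$ with effect
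$$y_0-x_0+\rho(x-b).\tag{1}$$

**The lattice.** Let $Z$ be the monoid of effects of closed walks at $c_0$. Let $Y=P+Z$, and let $\Gamma$ be the group generated by $Y$. No port vanishes on $\Gamma$, since $p_0+u\in\Gamma$.

Two walks with the same endpoints have effects congruent modulo $\Gamma$. Assign to each cell $c$ the coset $b+w_c+\Gamma$, where $w_c$ is the effect of a walk from $c_0$ to $c$. Edges translate these cosets as in (i).

In the linear case, $\mu$ clearly lies in these cosets. In the branching case, comparing (1) with its instance $x=b$ gives $\rho(x-b)\in\Gamma$. Hence $x-b\in\Gamma$ for all $x\in\mu\cap c_0$. Any other fact of $\mu$ can walk to $c_0$ after we add a large element of $\Delta$, so it too lies in its coset.

**The forms.** We construct a rational polyhedral cone $\mathcal K$ of linear forms with two properties.

- (K1) Every form in $\mathcal K$ is increasing, vanishes on $\Delta$, and is bounded below on $\mu$.
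- (K2) If all ports and all forms in $\mathcal K$ are nonnegative at a real vector $a$, then so is every form that is nonnegative on $Y$.

In the linear case, take the increasing forms that are nonnegative on $P$. These are exactly the forms that are nonnegative on $Y$. Steps depend only on $W$, so they form a tame set, and $\mathcal K$ is rational polyhedral.

In the branching case, take the forms that vanish on $\Delta$ and are bounded below on $\mu$. They are increasing, because after adding an element of $\Delta$ to a fact of $\mu$ we can repeat a closed walk any given number of times.

A form $\varphi$ vanishing on $\Delta$ is bounded below on $\mu$ exactly when there are numbers $\pi(c)$ such that
$$\varphi\Big(y-\sum_ix_i\Big)+\sum_i\pi(\text{cell of }x_i)\ \ge\ \pi(\text{cell of }y)\tag{2}$$
for every rule with conclusion $y$, internal premises $x_i$, and remaining premises in $W$. Sufficiency follows by induction on derivations.

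For necessity, put $\pi(c)=\inf\varphi(\mu\cap c)$. Choose any $x_i'\in\mu$ in the cell of $x_i$, for each $i$. For large $\delta\in\Delta$, conditions (M1) and (M2) give $y+\sum_i(x_i'+\delta-x_i)\in\mu$. Taking infima gives (2).

The inequality (2) depends only on $y$, on $\sum_ix_i$, and on the number of premises in each cell. These data form a tame set by (T1). So $\mathcal K$ is rational polyhedral by Lemma 4.1(c).

For (K2), let $\psi$ be nonnegative on $Y$. It has a potential, so it is bounded below on the effects (1). Thus $\psi\circ\rho$ is bounded below on $\mu\cap c_0$, and on all of $\mu$ by walking to $c_0$ as before. Hence $\psi\circ\rho\in\mathcal K$. Since $\bar\sigma(a)$ lies in the cone of $\Delta$, we get
$$\psi(a)=\psi(\rho(a))+\psi(\bar\sigma(a))\ge0.$$

**The frame.** Let $\Phi$ consist of the ports and of finitely many integer generators of $\mathcal K$, omitting those that vanish on $\Gamma$. Let $H$ consist of the facts of $C$ in the chosen cosets at which the potentials of these generators are at least $-B$. Choose $B$ so large that $\mu\subseteq H$. This is a frame satisfying (i).

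**Filling.** Let $p\in Q$ have support $\Phi$. By (K2) and duality, $p$ lies in the relative interior of the cone of $Y$.

For any $v\in\Gamma$ and $N\ge1$, there is then a positive multiple $N'$ of $N$ with $v+N'p\in Y$. To see this, write $v=v_1-v_2$ with $v_1,v_2\in Y$. For a large multiple $m$ of $N$, the vector $mp-v_2$ lies in the cone of $Y$. So $k(mp-v_2)\in Y$ for some $k\ge1$, and $v+kmp\in Y$.

In particular, there is $N\ge1$ with
$$Np=p_0+u+p_1+z_1,\qquad p_1\in P,\ z_1\in Z.$$
Let $x\in H$ lie in the cell $c$. Every residue class modulo $N$ contains some $s\ge0$ with
$$x+sp=b+p_2+z_2+w_c,\qquad p_2\in P,\ z_2\in Z.$$
For large $t$, the fact $b+p_2+t(p_0+p_1)$ is in $\mu$, since $\mu$ fills $L$. From it, follow the walk for $u$ exactly $t$ times, then the walk for $z_1$ exactly $t$ times, then those for $z_2$ and $w_c$.

This is possible for large $t$. During the repetitions of $u$, the ports where $P$ vanishes start each repetition at or above their value in $b'$. The other ports are at least $t-O(1)$, because both $p_0$ and $p_0+u$ are positive there. Afterwards we stay within a constant distance of the segment from $t(p_0+p_1+u)$ to $tNp$, so all ports are at least $t-O(1)$. We arrive at $x+(s+tN)p$, which proves (ii). ∎

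### 5.5 The boundary

Fix this frame. Let $A_n$ be the set of facts reachable, by zero or more steps, from facts of $H$ of depth at least $n$. These sets decrease with $n$. Each is an upward-closed subset of $H$, and is therefore semilinear.

**Lemma 5.4.** *If a linear set $S\subseteq H$ lies in one cell and meets every $A_n$, then $\mu$ fills $S$.*

*Proof.* The periods of $S$ lie in $Q$. Let $x\in S$, and let $p$ be an interior direction. The forms outside the support of $p$ are constant on $S$.

Take $y\in S\cap A_n$ for a large $n$. It is reached from a fact of large depth. By prefixing a fixed walk, we may assume that this fact lies in the cell of $y$. Write it as $y+v$. For large $n$, all forms outside the support of $p$ are positive at $v$. So $q=v+mp$ is in $Q$ and has support $\Phi$, for some $m\ge1$.

Let $s$ be so large that $y\preceq x+sp$. By Lemma 5.3, $x+sp+tq\in\mu$ for large $t$. For $0\le j<t$, we have
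$$y+v\ \preceq\ x+sp+(t-j)q+jmp.$$
So we can apply shifted copies of the steps from $y+v$ to $y$ a total of $t$ times. This gives $x+(s+tm)p\in\mu$. Using $m$ consecutive values of $s$ proves the claim. ∎

Call $A\subseteq H$ a *trap* if it is upward closed, is closed under steps, and contains all facts of $H$ of large enough depth. Each $A_n$ is a trap. For a trap $A$, we apply Section 5.2 to $D=H\setminus A$.

**Lemma 5.5.** *For every trap, the backward system is solvable.*

*Proof.* We check (∗). Take a live rule in layer $F$, with conclusion $y$ and two premises $x,x'$ labelled $F$. Let $\{i,j\}$ be a pair with $i\in F$ and $j\notin F$. By symmetry, assume that $i$ lies in the side $\sigma$ of (M3). Let $p\in Q$ have support $F$.

Suppose that $x+a\in\mu$ for vectors $a\in M\cap\Gamma_F$ with $a_i$ arbitrarily large. Then $y+a\in\mu$, and this fact has label $F$ by Lemma 5.2. By (M3) and (M1), there are steps
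$$x'+a_i(e_i+e_j)+tp\ \to\ y+a+tp\qquad(t\in\mathbb N).$$
Their targets are in $D$, so their sources are too. Since $D$ is downward closed, $x'+\mathbb N(p+e_i+e_j)\subseteq D$. This contradicts the maximality of the label $F$ of $x'$. ∎

A *$U$-step* is defined like a step, but with the other premises in $U$. We will use the following observation twice.

> (∗∗) Let the trap $A$ be closed under $U$-steps. Suppose that a rule has all premises in $U$, all internal premises in $H$, and a conclusion $y\in D$ with label $F$. Then each internal premise is in $D$ and has a label containing $F$.

Indeed, let $p$ witness the label, and let $x$ be an internal premise. There are $U$-steps from $x+tp$ to $y+tp\in D$, so $x+\mathbb Np\subseteq D$.

Take $A=A_n$ and $U=\mu\cup W$. By (∗∗) and induction on derivations, every fact of $\mu\setminus A_n$ is derivable in the backward system with each of its labels. So $\mu\setminus A_n$ is tame, by Lemma 5.5.

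Now let $S$ be semilinear. Write $S\cap H$ as a finite union of linear sets, each inside one cell. By Lemma 5.4, each of them is filled by $\mu$ or misses some $A_n$. In the latter case, $\mu$ agrees on it with the tame set $\mu\setminus A_n$. Therefore **$\mu$ is tame**.

The same argument gives:
$$\text{every semilinear }T\supseteq\mu\text{ contains some }A_n.\tag{3}$$
Indeed, $\mu$ fills none of the finitely many linear pieces of $H\setminus T$, so each of them misses some $A_n$.

### 5.6 Closing the invariant

By (T2), each $A_n$ is closed under $U$-steps for some semilinear $U\supseteq\mu\cup W$. We need a trap that also lies inside its own set $U$. Statement (3) does not suffice, because $U$ changes with $n$. The next lemma gives a family of traps for which one $U$ works throughout.

**Lemma 5.6.** *There are a number $n_0$ and finitely many integer potentials $\hat\psi_1,\dots,\hat\psi_m$ with the following properties. Each $\psi_i$ is a nontrivial nonnegative combination of $\Phi$. For every $n$, there is $\lambda$ such that $A_n$ contains*
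$$B_\lambda=\{x\in A_{n_0}\mid\hat\psi_i(x)\ge\lambda\text{ for all }i\}.$$

*Proof.* Let $G\subseteq\Phi$ be non-empty. Consider the image in $\mathbb R^G$ of the cone of effects of closed walks at $c_0$. Either it meets the open negative orthant, or a hyperplane separates them. So one of the following holds.

1. All forms in $G$ are negative on the effect of some closed walk. By repeating that walk, we get such a closed walk at every cell.
2. Some nontrivial nonnegative combination of $G$ is increasing. Since $\mu$ is tame, so is the set of steps. We can therefore choose the coefficients and the potential to be integral.

Collect one potential for each $G$ of the second kind, and one walk per cell for each other $G$. Choose $n_0\ge0$ so that these walks can be followed into all facts of depth at least $n_0$, and so that all facts of that depth in the chosen cosets belong to $H$.

Suppose that the claim fails for some $n$. Then there is a chain $y_1\preceq y_2\preceq\cdots$ in $A_{n_0}\setminus A_n$ along which every $\hat\psi_i$ tends to infinity, and each form in $\Phi$ is constant or tends to infinity. Let $G$ be the set of constant forms.

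The fact $y_1$ is reached from some $x_1\in H$ of depth at least $n_0$. So $y_k$ is reached from $x_k=x_1+(y_k-y_1)$. If $G$ is empty, then $x_k$ has depth at least $n$ for large $k$, a contradiction.

Otherwise $G$ is not of the second kind, since its potential would be constant along the chain. Let $z$ be the effect of its walk at the cell of $x_1$. For large $k$, the facts $x_k-jz$ with $0\le j\le n$ have depth at least $n_0$, and $x_k-nz$ has depth at least $n$. Repeating the walk leads from $x_k-nz$ to $x_k$. So $y_k\in A_n$, again a contradiction. ∎

*Proof of Theorem 4.3, concluded.* Let $T\supseteq\mu$ be semilinear. Since $\mu\cup W$ is tame, (T2) gives a semilinear $U\supseteq\mu\cup W$ such that:

- $R(U)\subseteq H$;
- $A_{n_0}$ is closed under $U$-steps;
- no $U$-step decreases any $\hat\psi_i$.

Every $B_\lambda$ is then a trap that is closed under $U$-steps. By (3) and Lemma 5.6, some $A=B_\lambda$ lies in $T\cap U$.

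By Lemma 5.5, the backward system for $D=H\setminus A$ has a semilinear invariant $\hat I$ that projects into $T\cap U$. We may take its enlarged set of inputs $W'$ inside $U\setminus C$. Define
$$I=A\cup\{x\in D\mid(F,x)\in\hat I\text{ for every label }F\text{ of }x\}.$$
This set is semilinear by Lemma 5.2, and it lies in $T\cap U\cap H$.

Consider a rule with premises in $I\cup W'$. Its conclusion $y$ lies in $H$. If $y\in A$, then $y\in I$. Otherwise let $F$ be any label of $y$. By (∗∗), each internal premise $x$ is in $D$ and has a label $F'\supseteq F$. Since $x\in I$, we have $(F',x)\in\hat I$. Hence $(F,y)\in\hat I$. As $F$ was arbitrary, $y\in I$. So $I$ is an invariant, and the system is solvable. ∎

## 6 From two-counter machines to unstable skeletons

We now prove the second half of Theorem 1.2. Fix a skeleton with a closed walk of length $\ell$ whose map has fewer periodic points than the least fan-out on the walk. We reduce from the halting problem for two-counter machines.

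**Young strands.** Unroll the walk into an infinite periodic sequence of nonterminals, indexed by times $t\in\mathbb Z$. A strand at time $t$ is *old* if it is in the image of the maps from all earlier times. Otherwise it is *young*.

The number of old strands at each time is the number of periodic points. So there is always a young strand. By periodicity, there is $K$ such that no young strand at any time $t$ is in the image from time $t-K$. Take $K$ to be a multiple of $\ell$ with $K\ge2$.

At each time $t$, some young strand $s_t$ has a young image $s_t'$ at time $t+1$. To see this, note that the old strands at time $t+1$ are exactly the images of the old strands at time $t$. If the edge is a join, its map is injective, and any young strand will do. If it is a merge, its map is surjective, and we take a preimage of a young strand. Make these choices periodically.

**Registers.** For each time $t\ge0$ and $j\in\{1,2\}$, we implement a register $(t,j)$ on the VASS counter $(t\bmod K,j)$.

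- A *deposit* at time $t$ replaces the content $w$ of $s_t$ by $(-1)\,w\,(+1)$.
- A *withdrawal* at time $t+1$ replaces the content $w$ of $s_t'$ by $(+1)\,w\,(-1)$.

All subderivations off the walk will derive empty words. A register with $m$ deposits and $m'$ withdrawals then occupies a factor of the final word whose updates on its counter are
$$(+1)^{m'}(-1)^{m}(+1)^{m}(-1)^{m'}.$$
Registers that share a counter occupy disjoint factors, because $s_t'$ contains nothing written at time $t+1-K$ or earlier. Each factor has effect zero. It can be executed from zero exactly when $m'\ge m$.

Two more VASS counters record the total numbers of deposits and withdrawals. At the end of the word, a loop decrements them together. So the word leads from $0$ to $0$, for a suitable number of iterations of this loop, exactly when $m=m'$ for every register.

**The simulation.** The grammar begins with a fixed derivation of empty strands and then follows the walk. Its nonterminals store $t\bmod K$ and the state of the two-counter machine. Nothing is deposited at time 0.

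At each time $t\ge1$, it simulates one instruction. For each $j$, it repeats any number of times a withdrawal from $(t-1,j)$ paired with a deposit in $(t,j)$. The instruction modifies this as follows.

- An increment of counter $j$ makes one extra deposit.
- A decrement makes one extra withdrawal.
- A zero test omits all operations for $j$.

When the machine halts, the grammar makes only withdrawals. It then completes the current cycle, continues to the start symbol through a fixed context, and appends the final loop.

Since $m=m'$ for every register, the number of deposits in $(t,j)$ is the value of counter $j$ after $t$ instructions. So the grammar derives a word $w$ with $0\xrightarrow{w}0$ exactly when the machine halts. The grammar has the given skeleton, and its dimension $2K+2$ depends only on that skeleton. This completes the proof of Theorem 1.2. ∎

## 7 Conclusion

Reachability is decidable for VASS with any number of ordered stacks. Among the recursion patterns of multiple context-free grammars, stability is exactly the condition under which counters can be added.

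The complexity remains open. Our proof shows that certificates of unreachability exist, but it does not bound their size. It would be interesting to know whether the hyper-Ackermannian upper bound for one stack [12] extends to several, and whether additional stacks make the problem strictly harder.
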